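# Sign-changing solutions of Moser–Trudinger equations on arbitrary planar domains: quantization, compactness and infinite multiplicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $-\Delta u=\lambda ue^{u^2+a|u|^p}$, with Dirichlet data, has infinitely many sign-changing solutions on every smooth bounded planar domain, for all $\lambda>0$, $a>0$ and $1<p<2$. This is the two-dimensional analogue of the Devillanova–Solimini theorem. We also prove that bounded-energy sequences of solutions of Moser–Trudinger equations, including $-\Delta u=\lambda ue^{u^2}$, lose Dirichlet energy only in integer multiples of $4\pi$, with no assumption on sign or symmetry. Both results come from one identity, which balances an arbitrary cluster of bubbles against the value of the weak limit at the blow-up point.

## 1. Introduction

Let $\Omega\subset\mathbb R^2$ be a smooth bounded domain with Dirichlet eigenvalues $\lambda_j(\Omega)$. For $\lambda>0$, $a\in\mathbb R$ and $0<p<2$, consider
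$$-\Delta u=\lambda u e^{u^2+a|u|^p}\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega. \tag{1.1}$$
Its energy is $J(u)=\frac12\int|\nabla u|^2-\int F(u)$, where $F$ is the primitive of the nonlinearity with $F(0)=0$. This is the planar counterpart of the Brezis–Nirenberg problem.

### Previous results

**Multiplicity.** In dimensions at least $7$, Devillanova and Solimini [8] proved that the Brezis–Nirenberg problem has infinitely many solutions on every smooth bounded domain. Schechter and Zou [21] obtained infinitely many sign-changing ones.

In the plane, let $a>0$ and $\lambda<\lambda_1(\Omega)$. Adimurthi [1] found a positive solution of (1.1). For $1<p<2$, Adimurthi and Yadava [2] found a pair of sign-changing solutions, and infinitely many when $\Omega$ is a disc. For $p\le1$ and small $\lambda$, the disc has no radial sign-changing solution [3]. Infinitely many nonradial solutions on the disc are obtained by reflection [2, 18]. To my knowledge, all previous results giving infinitely many solutions of (1.1) require a symmetric domain.

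**Quantization.** Druet [9] proved that bounded-energy sequences of *positive* solutions lose Dirichlet energy in multiples of $4\pi$. Druet and Thizy [10] showed that, for $a=0$, the weak limit of a blowing-up positive sequence is zero. Quantization fails for Palais–Smale sequences [7].

For sign-changing solutions, Naimen [17], following [12], proved quantization and described the weak limit for *radial* solutions with a fixed number of nodal domains, assuming $a>0$ and $p<3/2$. For $a=0$, with a weight, Martinazzi, Thizy and Vétois [16] constructed nonradial solutions in which arbitrarily many bubbles cluster at a zero of a nontrivial weak limit. I know of no previous quantization theorem for general sign-changing solutions.

### New results

**Theorem 1.** *Let $\Omega$ be any smooth bounded planar domain, and let $\lambda>0$, $a>0$, $1<p<2$. For every $c$, the set of solutions of (1.1) with $J\le c$ is compact in $C^1(\overline\Omega)$. Moreover, (1.1) has sign-changing solutions $u_k$ with $J(u_k)\to\infty$.*

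The blow-up analysis applies to any sequence of classical solutions of
$$-\Delta u_n=h_nf_n(u_n)\ \text{ in }\Omega,\qquad u_n=0\ \text{ on }\partial\Omega,\qquad \sup_n\int_\Omega|\nabla u_n|^2<\infty. \tag{1.2}$$
Write $F_n(t)=\int_0^tf_n$ and $b_n=f_n'/f_n$. We use the following hypotheses.

**(H0)** The $h_n$ are uniformly Lipschitz and converge uniformly to $h_0>0$ on $\overline\Omega$. The $f_n\in C^1(\mathbb R)$ are odd, positive on $(0,\infty)$, and converge locally uniformly to $f_0$. The case $f_0\equiv0$ is allowed.

**(H1)** There are $T,C_0\ge1$ and $\alpha\in(0,1]$ such that, for all $n$ and all $t,t'\ge T$,
$$\max_{[0,T]}f_n\le C_0f_n(T),\qquad t^\alpha\le b_n(t)\le C_0t,\qquad b_n(t')\le C_0b_n(t)\ \text{ if }t'\le t+1 .$$

**(H2)** $b_n(t)/t\to2$ as $t\to\infty$, uniformly in $n$.

For $t\ge T$, define
$$K_n(t)=\frac{2F_n(t)}{f_n(t)}\log\frac{f_n(t)}{f_n(T)}-t,\qquad \underline\kappa=\liminf_{n,t\to\infty}K_n(t),\qquad \overline\kappa=\limsup_{n,t\to\infty}K_n(t).$$

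**Theorem 2.** *Assume (1.2), (H0) and (H1). Along a subsequence, $u_n$ converges weakly in $H_0^1(\Omega)$ to a solution $u_0\in C^1(\overline\Omega)$ of $-\Delta u_0=h_0f_0(u_0)$. There is a finite set $\mathcal S\subset\overline\Omega$ such that $u_n\to u_0$ in $C^1_{\rm loc}(\overline\Omega\setminus\mathcal S)$, and each $\xi\in\mathcal S$ is a limit of points $x_n$ with $|u_n(x_n)|\to\infty$. Moreover:*

**(A) Quantization.** *If (H2) holds, there are integers $N_\xi\ge1$ such that, as measures on $\overline\Omega$,*
$$|\nabla u_n|^2dx\rightharpoonup|\nabla u_0|^2dx+4\pi\sum_{\xi\in\mathcal S}N_\xi\delta_\xi .$$

**(B) Balance law.** *If $f_0\not\equiv0$, then for each $\xi\in\mathcal S$ there is a real number $\kappa\in[\underline\kappa,\overline\kappa]$ with $|\kappa|\le|u_0(\xi)|$. If (H2) also holds, then*
$$|\kappa|\le|u_0(\xi)|\le\sqrt{N_\xi}\,|\kappa| .$$

In particular, if $f_0\not\equiv0$ and either $\underline\kappa=+\infty$ or $\overline\kappa=-\infty$, there is no blow-up.

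**Corollary 3.** *In (1.2), let $h_n$ be as in (H0) and let $f_n(t)=\lambda_nte^{t^2+a|t|^{p_n}}$, where $a\in\mathbb R$, $0<\lambda_n\to\lambda\in[0,\infty)$ and $p_n\to p\in(0,2)$. Then the quantization in (A) holds. If $\lambda>0$, then also:*

1. *If $a=0$ or $p<1$, every blow-up point is a zero of $u_0$.*
2. *If $1\le p_n\to1$, then $|u_0(\xi)|\ge|a|/2$ at every blow-up point. If $p_n\equiv1$, also $|u_0(\xi)|\le\sqrt{N_\xi}\,|a|/2$.*
3. *If $a\neq0$ and $p>1$, there is no blow-up.*

Infinite multiplicity on general domains for $p\le1$ or $a\le0$ is not addressed here.

### The idea

Grossi, Mancini, Naimen and Pistoia [11] constructed solutions of (1.1), with $a=1$ and $p\downarrow1$, by placing one bubble of height $\beta$ on a background $u_0$ of the opposite sign. Their construction rests on the matching condition
$$\tfrac12\beta^{p-1}=|u_0(\xi)|+o(1),$$
and on a Pohozaev identity that replaces fine gradient estimates. It shows that compactness is not uniform as $p\downarrow1$. Related radial matching conditions appear in [15, 17].

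We turn this matching condition into a necessary condition for every cluster or tower of bubbles, with arbitrary signs. The role of $\frac12\beta^{p-1}$ is played by $K_n(\beta)$. For fixed $p>1$ it diverges, so no bounded background can balance it. The condition is obtained by integrating the Pohozaev identity over all scales, without expanding individual bubbles. The same identity excludes singular Liouville profiles and energy in necks. As a by-product, Corollary 3(2) proves the necessity conjectured in [11, Remark 1.2], apart from the endpoint $|u_0(\xi)|=\frac12$.

The pointwise estimates in Section 2 adapt those of Druet [9]. Lemma 7 is in the spirit of the ball constructions of Jerrard and Sandier [13, 20]. Section 6 follows the approximation strategy of [8], with a pseudo-index [5] and invariant neighbourhoods of cones [4, 14].

Besides standard elliptic theory and the basic properties of the Krasnoselskii genus [19], we use two results.

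* **Moser–Trudinger.** The integral $\int_\Omega e^{4\pi u^2}$ is bounded on the unit ball of $H_0^1(\Omega)$. Also, $e^{u^2}\in L^q(\Omega)$ for every $u\in H^1_0(\Omega)$ and $q<\infty$.
* **Chen–Li [6].** A smooth solution of $-\Delta U=e^U$ on $\mathbb R^2$ with $e^U\in L^1(\mathbb R^2)$ has $\int e^U=8\pi$.

## 2. Preliminary estimates

In Sections 2–5 we assume (1.2), (H0) and (H1), pass freely to subsequences, and usually omit the index $n$. Constants $c,C>0$ do not depend on $n$.

For $t\ge T$,
$$\max_{[0,t]}f\le C_0f(t),\qquad 0\le\log\frac{f(t)}{f(T)}\le C_0t^2,\qquad F(t)\le Ct^{-\alpha}f(t). \tag{2.1}$$
For the last bound, when $t\ge2T$, use $f(t')\le f(t)e^{-(t/2)^\alpha(t-t')}$ on $[t/2,t]$ and $f\le C_0f(t/2)$ on $[0,t/2]$.

Under (H2), the ratio $f(t')/f(t)$ lies between $e^{-(1\pm\varepsilon)(t^2-t'^2)}$ for $T_\varepsilon\le t'\le t$. Hence, as $t\to\infty$, uniformly in $n$,
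$$F(t)=(1+o(1))\frac{f(t)}{2t},\qquad \log\frac{f(t)}{f(T)}=(1+o(1))t^2,\qquad K(t)=o(t). \tag{2.2}$$

Set
$$\mathcal E=h\,uf(u),\qquad V=f'(\max\{|u|,T\}).$$
Then $\int_\Omega\mathcal E=\int_\Omega|\nabla u|^2\le C$, and
$$|f(u)|+F(u)\le CV\le C(1+\mathcal E).$$
Under (H2), also $\mathcal E\le CV$.

The bound on $\int\mathcal E$ makes $f_n(u_n)$ equi-integrable, so the weak limit $u_0$ solves the limit equation. By (2.1) and Moser–Trudinger, $u_0\in C^1(\overline\Omega)$.

### Charts

Near an interior point we translate and dilate. Near a boundary point we flatten the boundary by a conformal map, which is a smooth diffeomorphism up to the boundary by the Kellogg–Warschawski theorem. We absorb the conformal factor in $h$, and extend $u$ oddly and $h$ evenly.

In both cases we obtain $C^2$ solutions of $-\Delta u=hf(u)$ on $\overline B_2$. They are bounded in $H^1(B_2)$, the weights are as in (H0), and $\int_{B_2}(\mathcal E+V)\le C$. The measure $\mathcal E\,dx$ is invariant under these changes of coordinates.

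**Lemma 4.** *Work in a chart. Let $L$ be a sufficiently large constant, $\ell=V^{-1/2}$ and $X=\overline B_1\cap\{V\ge L\}$. Then*
$$\int_{B(x,2\ell(x))}V\ge c\qquad(x\in X). \tag{2.3}$$
*There is a set $S_n\subset X$ of at most $N$ points, with $N$ independent of $n$, such that $\operatorname{dist}(x,S_n)^2V(x)\le16$ on $X$.*

*Proof.* Start at $x$. If some $x'\in B(x,\ell(x))$ has $\ell(x')<\ell(x)/2$, move to $x'$ and repeat. The process ends at a point $y$ with $V(y)\ge L$ such that $B(y,\ell(y))\subset B(x,2\ell(x))$ and $V\le4V(y)$ on $B(y,\ell(y))$.

For large $L$ we have $t=|u(y)|\ge T+1$. By oddness, assume $u(y)=t$. At points of $B(y,\ell(y))$ where $|u|\ge t$, (H1) gives
$$e^{b(t)(|u|-t)/C_0}\le \frac{f(|u|)}{f(t)}\le4C_0 .$$
At the other points, $|f(u)|\le C_0f(t)$. Thus $U(\zeta)=b(t)\big(u(y+\ell(y)\zeta)-t\big)$ satisfies $U\le C$ and $|\Delta U|\le C$ on $B_1$, and $U(0)=0$.

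Harnack's inequality and gradient estimates give $|U|\le1$ on a fixed smaller disc. There $V\ge cV(y)$ by (H1). This proves (2.3).

Now choose $x_1,x_2,\dots$ successively, with $x_k$ maximizing $V$ among the points $x\in X$ that satisfy
$$|x-x_i|\ge2\ell(x)+2\ell(x_i)\quad\text{for all }i<k.$$
By (2.3), this stops after boundedly many steps. Given $x\in X$, let $i$ be the first index for which the displayed inequality fails. Then $\ell(x_i)\le\ell(x)$, so $|x-x_i|<4\ell(x)$. ∎

Cover $\overline\Omega$ by finitely many charts. Along a subsequence, $V$, and hence $\Delta u$, is locally bounded outside a finite set. Along a further subsequence, each point of this set is either a blow-up point or has a neighbourhood on which $u_n$ is bounded. Elliptic estimates now give the assertions of Theorem 2 that precede (A).

### The setting at a blow-up point

Fix $\xi\in\mathcal S$ and a chart centred at $\xi$ in which $u_n\to u_0$ in $C^1_{\rm loc}(\overline B_2\setminus\{0\})$. Fix $M\ge\max\{T,\|u_0\|_\infty+2\}$ and put
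$$E=\{x\in B_1:|u(x)|>M\},\qquad Q=\int_Eh|f(u)| .$$
The sets $E$ shrink to $0$, and $0<Q\to0$ by equi-integrability.

We have $\max_{\overline B_1}V\to\infty$, since otherwise a subsequence of $u_n$ would be bounded near $0$. Take $L>\sup_n\max_{[T,M]}f_n'$ in Lemma 4. Then $\emptyset\ne S_n\subset E$ for large $n$. With $d=\operatorname{dist}(\cdot,S_n)$,
$$d^2V\le C\ \text{ on }B_1,\qquad \liminf_{n}\int_E\mathcal E>0. \tag{2.4}$$
The second statement follows from (2.3) at a maximum point of $V$.

Write $u=v+w$, where
$$v(x)=\frac1{2\pi}\int_E\log\frac1{|x-y|}\;h(y)f(u(y))\,dy .$$
Since $\Delta w$ is bounded on $B_1$ and $v\to0$ in $L^1(B_1)$, we have $w\to u_0$ in $C^1(\overline B_{1/2})$. In particular,
$$|\nabla u(x)|\le C+C\int_E\frac{|f(u(y))|}{|x-y|}\,dy\qquad(x\in B_{1/2}). \tag{2.5}$$

Below, "near $0$" means uniformly on $B_{\rho_n}\setminus S_n$, for any given sequence $\rho_n\to0$.

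**Lemma 5.** *Near $0$:*

*(a) $d|\nabla u|=o(1)$.*

*(b) $|v|\le CQ\log\frac1{Qd}$. Consequently $d|u|=o(1)$, and $d\le e^{-c/Q}$ on $E$.*

*(c) Under (H2), $d\,|u|\,|\nabla u|\le C$.*

*Proof.* Splitting at $|x-y|=d(x)/2$ and using (2.4) gives
$$\int_{B_1}\frac{V(y)}{|x-y|}\,dy\le \frac C{d(x)}. \tag{2.6}$$
For every fixed $t\ge T$ we have $|f(u)|\le C_t+t^{-\alpha}V$. Thus $d|\nabla u|\le C_td+Ct^{-\alpha}$, which proves (a).

For (b), split the integral defining $v$ at $|x-y|=Qd(x)$. On the inner part use $|f(u(y))|\le Cd(x)^{-2}$, and on the outer part bound the logarithm. This gives the estimate on $v$. Since $|v|\ge1$ on $E$, the consequences follow.

For (c), we may assume $t=|u(x)|\ge2T$, by (a). Where $|u(y)|>t/2$ we have $|f(u(y))|\le CV(y)/t$. By (2.6), these points contribute at most $C/(td(x))$ to (2.5). At the remaining points,
$$|f(u(y))|\le C_0f(t/2)\le C_0e^{-t/2}f(t)\le Ce^{-t/2}d(x)^{-2}.$$
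Splitting at $|x-y|=td(x)$ bounds their contribution by $C(te^{-t/2}+Q/t)/d(x)$. The constant term of (2.5) is handled by $d|u|=o(1)$. ∎

Introduce the logarithmic scale and the set on which the nonlinearity matters:
$$s(r)=\log\frac1r-\frac12\log f(T),\qquad \sigma=s(d),\qquad G=\{x\notin S_n:\ \sigma>0,\ d^2V\ge\sigma^{-4}\}.$$
Since $s(r)\ge\log(1/r)-C$, we have $\sigma\to\infty$ near $0$, and $\sigma\ge c/Q$ on $E$.

**Lemma 6.** *At points of $G$ near $0$,*
$$|u|\ge c\sqrt\sigma,\qquad \log\frac{|f(u)|}{f(T)}=2\sigma+O(\log|u|). \tag{2.7}$$
*Moreover,*
$$\int_EF(u)\le CQ^{1+\alpha/2},\qquad \int_EF(u)\left|2\sigma-\log\frac{|f(u)|}{f(T)}\right|=o(Q). \tag{2.8}$$

*Proof.* We have $d^2f(T)=e^{-2\sigma}$. Hence $\log(V/f(T))=2\sigma+O(\log\sigma)$ on $G$. The left side is at most $C\max\{|u|,T\}^2$, so $|u|\ge c\sqrt\sigma$. Since $1\le b(|u|)\le C_0|u|$, (2.7) follows.

On $E\cap G$ we therefore have $|u|\ge cQ^{-1/2}$, and $F(u)\le C|u|^{-\alpha}|f(u)|$. This gives both estimates in (2.8) for the integrals over $E\cap G$.

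On $E\setminus G$ we have $F(u)\le Cd^{-2}\sigma^{-4}$ and $0\le\log(|f(u)|/f(T))\le2\sigma+C$. Both integrals over this set are thus at most
$$C\int_Ed^{-2}\sigma^{-3}\le CN\int_0^{e^{-c/Q}}\frac{dr}{r\,s(r)^3}\le CQ^2. \qquad∎$$

## 3. A Pohozaev identity integrated over all scales

On a circle, let $u_\nu$ and $u_\theta$ denote the unit normal and unit tangential derivatives. Multiplying the equation by $(x-z)\cdot\nabla u$ gives
$$t\int_{\partial B(z,t)}\big(u_\nu^2-u_\theta^2+2hF(u)\big)=\int_{B(z,t)}\big(4h+2(x-z)\cdot\nabla h\big)F(u). \tag{3.1}$$
We will integrate this over the following annuli.

**Lemma 7.** *Let $S\subset\mathbb R^2$ be nonempty with at most $N$ points, let $d=\operatorname{dist}(\cdot,S)$, and let $\rho>0$. There are at most $C_N$ disjoint annuli $A_j=\{r_j<|x-z_j|<R_j\}$, with $z_j\in S$ and $0\le r_j<R_j\le\rho$, such that:*

*(i) Every $z\in S$ satisfies $|z-z_j|\le r_j/10$ or $|z-z_j|\ge10R_j$. In particular, $\frac9{10}|x-z_j|\le d(x)\le|x-z_j|$ on $A_j$.*

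*(ii) $\displaystyle\int_{\{d<2\rho\}\setminus\bigcup A_j}d^{-2}\le C_N$.*

*(iii) For $x\notin S$,*
$$\left|\sum_j\log^+\frac{R_j}{\max\{r_j,|x-z_j|\}}-\log^+\frac\rho{d(x)}\right|\le C_N .$$

*Proof.* Remove from $(0,\rho)$ the intervals $[\delta/10,10\delta]$, where $\delta$ runs over the distances between distinct points of $S$. The removed set has $dt/t$-measure at most $C_N$. At most $C_N$ open intervals remain.

For a remaining interval $(r,R)$, each distance is at most $r/10$ or at least $10R$. So $|z-z'|\le r/10$ is an equivalence relation on $S$. Take one annulus with radii $r,R$ about a representative of each class. Property (i) holds.

Annuli from the same interval have centres at least $10R$ apart. Annuli from different intervals have disjoint ranges of $d$, because the intervals are separated by a factor of at least $100$. Hence the annuli are disjoint.

If $r<d(x)<R/2$ for a remaining interval $(r,R)$, then $x$ lies in one of its annuli. On the set in (ii), $d$ therefore takes values in a set of $dt/t$-measure at most $C_N$. Polar coordinates about the points of $S$ give (ii).

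The sum in (iii) equals $\int_0^\rho m(t)\,dt/t$, where
$$m(t)=\#\{j:\ r_j<t<R_j,\ |x-z_j|<t\}.$$
Always $m(t)\le1$. Also $m(t)=0$ if $t\le d(x)$, and $m(t)=1$ if $t>2d(x)$ and $t$ was not removed. This proves (iii). ∎

Call a sequence of discs $D=B(z,r)$ *admissible* if $z\in S_n$, $r\to0$, and $B(z,2r)\setminus B(z,r/2)$ contains no point of $S_n$.

**Proposition 8.** *For admissible discs,*
$$\int_{\partial D}u\,u_\nu+4s(r)\int_{D\cap E}hF(u)=\int_{D\cap E}h\,K(|u|)\,|f(u)|+o(Q+r). \tag{3.2}$$

*Proof.* Apply Lemma 7 to $S_n\cap D$ with $\rho=r/2$. The discs $B(z_j,R_j)$ lie in $D$. On $D$, the function $d$ equals the distance to $S_n\cap D$, and $d<r$.

Divide (3.1), centred at $z_j$, by $t$. Integrate over $(r_j,R_j)$ and sum over $j$. By (iii),
$$\sum_j\int_{A_j}(u_\nu^2-u_\theta^2)=4\int_DhF(u)\log\frac rd+O\Big(\int_DF(u)\Big).$$
On $D\setminus E$ the function $u$ is bounded, and $\int_D(1+\log(r/d))\le Cr^2$. Using the first estimate in (2.8), we obtain
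$$\sum_j\int_{A_j}(u_\nu^2-u_\theta^2)=4\int_{D\cap E}hF(u)\,(\sigma-s(r))+o(Q+r). \tag{3.3}$$

We next show that the left side equals $\int_D|\nabla u|^2+o(Q+r)$. Let $X=D\setminus\bigcup A_j$. For every $y$,
$$\int_X\frac{dx}{d(x)|x-y|}\le C.$$
Indeed, the part where $|x-y|\ge d(x)/2$ is controlled by (ii). On the other part, $|x-y|<d(y)$ and $d(x)>\frac23d(y)$. Thus (2.5) gives $\int_X|\nabla u|/d\le C(Q+r)$. By Lemma 5(a),
$$\int_X|\nabla u|^2=o(Q+r).$$

For the tangential terms, translate so that $z_j=0$. The unit tangential derivative of $x\mapsto\log|x-y|$ is bounded by $\min\{|x-y|^{-1},|y||x-y|^{-2}\}$. The integral
$$\int_{\mathbb R^2}\frac1{|x|}\min\Big\{\frac1{|x-y|},\frac{|y|}{|x-y|^2}\Big\}\,dx$$
is finite, and independent of $y\ne0$ by scaling. From $u=v+w$ we get $\int_{A_j}|u_\theta|/|x-z_j|\le C(Q+r)$. Lemma 5(a) and (i) then give
$$\int_{A_j}u_\theta^2=o(Q+r).$$

Combining these estimates with (3.3) and the second estimate in (2.8),
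$$\int_D|\nabla u|^2=2\int_{D\cap E}hF(u)\log\frac{|f(u)|}{f(T)}-4s(r)\int_{D\cap E}hF(u)+o(Q+r).$$
On the other hand, multiplying the equation by $u$ gives
$$\int_D|\nabla u|^2=\int_{\partial D}u\,u_\nu+\int_{D\cap E}h\,uf(u)+O(r^2).$$
Comparing the two formulas proves (3.2). ∎

## 4. Quantization

Assume (H2) throughout this section. Since $K(t)=o(t)$, for every $\varepsilon>0$,
$$\int_Eh\,|K(|u|)|\,|f(u)|\le\varepsilon\int_E\mathcal E+C_\varepsilon Q.$$
So for admissible discs (3.2) reduces to
$$-\int_{\partial D}u\,u_\nu=4s(r)\int_{D\cap E}hF(u)+o(1). \tag{4.1}$$

**Lemma 9 (profiles).** *Let $y_n\in G$ with $y_n\to0$. Put $r_n=d(y_n)$, $t_n=u_n(y_n)$ and*
$$U_n(\zeta)=2t_n\big(u_n(y_n+r_n\zeta)-t_n\big).$$
*Along a subsequence, $(S_n-y_n)/r_n$ converges locally to a finite set $Z$ with $\operatorname{dist}(0,Z)=1$, and $2r_n^2\mathcal E(y_n)\to\mu\in[0,\infty)$. Also $U_n\to U$ in $C^1_{\rm loc}(\mathbb R^2\setminus Z)$, and locally uniformly off $Z$,*
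$$u_n(y_n+r_n\,\cdot)/t_n\to1,\qquad 2r_n^2\,\mathcal E(y_n+r_n\,\cdot)\to\mu e^U.$$
*Furthermore:*

*(a) If $\mu>0$, then $\int_{\mathbb R^2}\mu e^U=8\pi$.*

*(b) If $\mu=0$ and $Z=\{\zeta_0\}$, then $U=-m\log|\zeta-\zeta_0|$ with $m\in\{0,4\}$.*

*Proof.* By (2.2), (2.7) and Lemma 5(b),
$$t_n^2=(2+o(1))\,s(r_n)\to\infty,\qquad r_nt_n\to0. \tag{4.2}$$
Lemma 5(c) says that $|\nabla(u^2)|\le C/d$. Hence $u_n(y_n+r_n\,\cdot)^2-t_n^2$ is locally bounded on the connected set $\mathbb R^2\setminus Z$. It follows that $u_n(y_n+r_n\,\cdot)/t_n\to1$ and that $U_n$ is locally bounded there.

The numbers $r_n^2\mathcal E(y_n)$ are bounded by (2.4). By (H2), $-\Delta U_n=(\mu+o(1))e^{U_n}$ locally. This gives the stated convergences. Using Fatou's lemma for the last property,
$$-\Delta U=\mu e^U\ \text{ off }Z,\qquad|\nabla U|\le \frac C{\operatorname{dist}(\cdot,Z)},\qquad\mu e^U\in L^1(\mathbb R^2).$$

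Fix $\zeta_0\in Z$ and write $\varrho=|\zeta-\zeta_0|$. The oscillation of $U$ on $\{\varepsilon<\varrho<2\varepsilon\}$ is bounded as $\varepsilon\to0$. Integrability therefore gives $\mu e^U=o(\varrho^{-2})$.

Let $\widetilde U$ be the logarithmic potential of $\mu e^U$ restricted to a small disc about $\zeta_0$. Then $\widetilde U\ge0$ on that disc. Splitting as in (2.6) and using dominated convergence, $|\nabla\widetilde U|=o(1/\varrho)$. The function $U-\widetilde U$ is harmonic on the punctured disc and has gradient $O(1/\varrho)$. Thus, for some $m\in\mathbb R$,
$$U=-m\log\varrho+\widetilde U+\text{(harmonic on the disc)},\qquad \nabla U=-m\frac{\zeta-\zeta_0}{\varrho^2}+o(1/\varrho). \tag{4.3}$$

Choose $z_n\in S_n$ with $(z_n-y_n)/r_n\to\zeta_0$. For small fixed $\varepsilon$, the discs $D=B(z_n,\varepsilon r_n)$ are admissible. By (4.2), $t_n^2\int_{D\setminus E}F(u)\to0$. So (4.1), (4.2) and (3.1) give
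$$-\int_{\partial D}u\,u_\nu=\big(\tfrac12+o(1)\big)\,t_n^2\,\varepsilon r_n\int_{\partial D}\big(u_\nu^2-u_\theta^2+2hF(u)\big)+o(1).$$
Letting $n\to\infty$ and using (2.2),
$$-\frac12\int_{\varrho=\varepsilon}U_\nu=\frac\varepsilon8\int_{\varrho=\varepsilon}\big(U_\nu^2-U_\theta^2+2\mu e^U\big).$$
Letting $\varepsilon\to0$ gives $\pi m=\pi m^2/4$. Hence $m\in\{0,4\}$.

If $\mu>0$, then $m=4$ contradicts $e^U\in L^1$, because $\widetilde U\ge0$. So $m=0$ at every point of $Z$. By (4.3), $U$ solves the equation in distributions on $\mathbb R^2$, and $|U|=o(\log(1/\varrho))$ at each point of $Z$. Thus $e^U\in L^2_{\rm loc}$ and $U$ is smooth. The Chen–Li theorem gives (a).

In case (b), $U+m\log\varrho$ is an entire harmonic function whose gradient tends to zero at infinity. It vanishes at $0$, so it vanishes identically. ∎

**Lemma 10 (necks).** *Let $A=\{r_n<|x-z_n|<R_n\}$, with $z_n\in S_n$ and $0\le r_n<R_n\to0$. Suppose that, for some $\Lambda_n\to\infty$, every $z\in S_n$ satisfies $|z-z_n|\le r_n/\Lambda_n$ or $|z-z_n|\ge\Lambda_nR_n$. If $\sup_Ad^2\mathcal E\to0$, then $\int_A\mathcal E\to0$.*

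*Proof.* On $A$ we have $d=(1+o(1))|x-z_n|$. For a unit vector $\omega$ and $r\in(r_n,R_n)$, put
$$\phi(r)=r^2\,(uf(u))(z_n+r\omega),\qquad\psi(r)=s(r)^3\phi(r).$$
We claim that for large $n$ and all $\omega$,
$$|r\phi'(r)|\ge\phi(r)\quad\text{whenever }\psi(r)\ge1. \tag{4.4}$$
Otherwise, choose points $y_n$ at which this fails. Since $\mathcal E\le CV$, they satisfy $d^2V\ge c\sigma^{-3}$, so they lie in $G$. Lemma 9(b) applies, with $\zeta_0=\lim(z_n-y_n)/d(y_n)$. At $y_n$,
$$\frac{r\phi'}\phi=2+\big(1+|u|\,b(|u|)\big)\frac{r\,\partial_ru}u\longrightarrow2-m\in\{2,-2\}.$$
This contradiction proves (4.4).

Now $r\psi'/\psi=r\phi'/\phi-3/s$, and $s\ge s(R_n)\to\infty$. Hence $\phi$ and $\psi$ are strictly monotone on each component of $\{\psi>1\}$. No component can have both endpoints inside $(r_n,R_n)$, since $\psi$ would equal $1$ at both. So there are at most two components.

On each of them, $\int\phi\,dr/r\le\int|\phi'|\,dr\le\sup\phi$. Elsewhere $\phi\le s^{-3}$. Therefore
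$$\int_{r_n}^{R_n}\phi\,\frac{dr}r\le2\sup\phi+\frac1{2s(R_n)^2}\to0$$
uniformly in $\omega$. Integrate over $\omega$. ∎

**Proof of Theorem 2(A).** For $x,y\notin S_n$, put
$$\operatorname{sep}(x,y)=\frac{|x-y|}{\min\{d(x),d(y)\}},\qquad\mathcal N(y,\Lambda)=\{x:\operatorname{sep}(x,y)\le\Lambda\}.$$
By the triangle inequality, for every $z\in S_n$,
$$\frac{d(x)}{d(y)}\le1+\operatorname{sep}(x,y),\qquad\frac{|x-z|}{|y-z|}\le1+\operatorname{sep}(x,y). \tag{4.5}$$
In particular, if $\mathcal N(y,\Lambda)$ meets $\mathcal N(y',\Lambda)$, then $\operatorname{sep}(y,y')\le2\Lambda(1+\Lambda)$.

Call a sequence $y_n\to0$ a *bubble* if $\liminf(d^2\mathcal E)(y_n)>0$. Then $y_n\in G$ for large $n$, and Lemma 9(a) applies. After rescaling, and for large $n$, the set $\mathcal N(y_n,\Lambda)$ lies in a fixed compact subset of $\mathbb R^2\setminus Z$. It contains any given compact subset once $\Lambda$ is large.

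Hence, if $\Lambda_n'\to\infty$ slowly enough, the sets $\mathcal N(y_n,\Lambda_n')$ shrink to $0$, the function $u_n$ has one sign on each, and
$$\int_{\mathcal N(y_n,\Lambda_n')}\mathcal E\to4\pi.$$

The energy bound therefore limits the number $k$ of bubbles $y_n^1,\dots,y_n^k$ whose mutual separations tend to infinity. Take $k$ maximal over all subsequences, and pass to a subsequence that realizes it. Choose $\Lambda_n'$ so that the sets $\mathcal N^i=\mathcal N(y_n^i,\Lambda_n')$ are as above and disjoint. Maximality implies:

> $(*)$ If sets shrink to $0$ and $\min_i\operatorname{sep}(\cdot,y_n^i)\to\infty$ uniformly on them, then $d^2\mathcal E\to0$ uniformly on them.

Choose $\rho_n\to0$ so that $\{d<\rho_n\}$ contains $E$ and all the $\mathcal N^i$. Let
$$Y=\{0<d<\rho_n\}\setminus\bigcup_i\mathcal N^i.$$
By $(*)$, $\eta_n=\sup_Yd^2\mathcal E\to0$. Choose $\Lambda_n\to\infty$ with $\eta_n\log\Lambda_n\to0$.

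Apply Lemma 7 to $S_n$ and $\rho_n$. From each $A_j$, delete the points for which $|x-z_j|$ is within a factor $\Lambda_n$ of one of the numbers
$$r_j,\quad R_j,\quad|y_n^1-z_j|,\ \dots,\ |y_n^k-z_j|.$$
Boundedly many annuli remain. By Lemma 7(i), (4.5) and $(*)$, each satisfies the hypotheses of Lemma 10. So the integral of $\mathcal E$ over them tends to zero.

On the rest of $Y$, the integral of $d^{-2}$ is at most $C(1+\log\Lambda_n)$, by Lemma 7(ii). The integral of $\mathcal E$ there is thus at most $C\eta_n(1+\log\Lambda_n)\to0$. We conclude that $\int_Y\mathcal E\to0$.

Since $\mathcal E$ is bounded on $B_1\setminus E$,
$$\int_{E\cap\{\pm u>0\}}\mathcal E\to4\pi k_\pm, \tag{4.6}$$
where $k_\pm$ count the positive and negative bubbles. By (2.4), $k_++k_-\ge1$.

For an interior point, put $N_\xi=k_++k_-$. For a boundary point, odd symmetry gives $k_+=k_-$, and half of the integral comes from $\Omega$; put $N_\xi=k_+$. Doing this at each point of $\mathcal S$ gives
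$$\mathcal E\,dx\rightharpoonup h_0u_0f_0(u_0)\,dx+4\pi\sum_{\xi\in\mathcal S} N_\xi\delta_\xi .$$
To finish, pass to the limit in
$$\int_\Omega\varphi|\nabla u_n|^2=\int_\Omega\varphi\,\mathcal E-\int_\Omega u_n\nabla u_n\cdot\nabla\varphi,\qquad\varphi\in C^1(\overline\Omega),$$
and use the same identity for $u_0$. ∎

## 5. The balance law

**Proof of Theorem 2(B).** We do not assume (H2) until the last step. Since $f_0\not\equiv0$, (2.1) gives $f_n(T)\ge c$. Thus $s(r)=\log(1/r)+O(1)$.

By the pigeonhole principle, along a subsequence there is a fixed integer $k\ge2$ such that no distance between points of $S_n$ lies in $(Q^{k+1},Q^{k-1})$. Put $r=Q^k$. The discs $B(z,r)$, $z\in S_n$, are admissible, and they cover $E$ by Lemma 5(b). Choose one of them, $D=B(z,r)$, with
$$Q_D:=\int_{D\cap E}h|f(u)|\ge Q/N.$$
Put
$$q=\int_{D\cap E}hf(u),\qquad P=\int_{D\cap E}hF(u).$$

By Lemma 5(b), every $y\in E$ satisfies $|y-z|\le2Qr$ or $|y-z|\ge r/(2Q)$. Also $|\nabla w|\le C\le CQ^2/r$. The formula for $v$ therefore gives, on $\partial D$,
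$$u=u_0(\xi)+o(1),\qquad\nabla u=-\frac q{2\pi r}\,\nu+O\Big(\frac{Q^2}r\Big). \tag{5.1}$$
By (2.8), $s(r)P=o(Q)$. Proposition 8 now yields
$$\int_{D\cap E}h\,K(|u|)\,|f(u)|=-u_0(\xi)\,q+o(Q_D). \tag{5.2}$$
This is the matching condition of [11], for an arbitrary cluster.

Let $\vartheta=\lim q/Q_D\in[-1,1]$ and $\kappa=-\vartheta\,u_0(\xi)$. Then $|\kappa|\le|u_0(\xi)|$. By (5.2), $\kappa$ is the limit of the averages of $K_n(|u_n|)$ with respect to the probability measures $h|f(u)|\,dx/Q_D$ on $D\cap E$.

Since $|E|\le Ce^{-2c/Q}$, these measures give vanishing mass to $\{|u|\le t\}$ for each fixed $t$. The $K_n$ are uniformly bounded on $[T,t]$. Hence $\underline\kappa\le\kappa\le\overline\kappa$.

Now assume (H2). The upper bound on $|u_0(\xi)|$ is trivial if $\xi\in\partial\Omega$, so let $\xi\in\Omega$. Inserting (5.1) in (3.1) gives
$$8\pi P=q^2+o(Q^2).$$
By (2.2), $f(t)^2=(2+o(1))F(t)\,tf(t)$ as $t\to\infty$. Bounded values of $u$ again contribute $o(Q)$ to $Q_D$. So Cauchy–Schwarz and (4.6) give
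$$Q_D^2\le(2+o(1))\,P\int_E\mathcal E+o(Q^2)=N_\xi\,q^2+o(Q^2).$$
Thus $|\vartheta|\ge N_\xi^{-1/2}$, and $|u_0(\xi)|\le\sqrt{N_\xi}\,|\kappa|$. ∎

**Proof of Corollary 3.** Put $g_n(t)=t^2+at^{p_n}$. Then $b_n=g_n'+1/t$, and (H0)–(H2) hold with $\alpha=1$ and $T$ large.

Integrating $f_n=f_n'/b_n$ by parts and using $b_n'/b_n^2=O(t^{-2})$ gives $F_n/f_n=1/g_n'+O(t^{-3})$. Hence, as $t\to\infty$, uniformly in $n$,
$$K_n(t)=\frac{2g_n-tg_n'}{g_n'}+O\Big(\frac{\log t}t\Big)=(1+o(1))\,a\Big(1-\frac{p_n}2\Big)t^{p_n-1}+o(1).$$
All the assertions follow from Theorem 2. ∎

## 6. Infinitely many sign-changing solutions

Fix $\lambda,a>0$ and $1<p<2$. Let $f(t)=\lambda te^{t^2+a|t|^p}$, and let $H=H_0^1(\Omega)$ with norm $\|u\|=\|\nabla u\|_2$.

### Step 1. Subcritical approximation

For $n\in\{1,2,\dots,\infty\}$, put
$$g_n(t)=t^2-(t-n)_+^2+at^p\quad(t\ge0),\qquad f_n(t)=\lambda te^{g_n(|t|)},$$
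and $J_n(u)=\frac12\|u\|^2-\int F_n(u)$. Then $J_1\ge J_2\ge\dots\ge J_\infty=J$.

The derivative $g_n'=2\min\{t,n\}+apt^{p-1}$ is increasing and satisfies $g_n'(2t)\le2g_n'(t)$. So (H0) and (H1) hold with $\alpha=(p-1)/2$ and $T$ large.

By convexity, $g_n(t')\ge g_n(t)-g_n'(t)(t-t')$. Integrating over $0<t'<t$,
$$\frac{F_n(t)}{f_n(t)}\ge\frac1{g_n'(t)}\Big(1-\frac1{tg_n'(t)}\Big).$$
Also $g_n\le tg_n'$, $\ \log(f_n(t)/f_n(T))\ge g_n(t)-C$, and
$$2g_n-tg_n'=a(2-p)t^p+2n(t-n)_+\ge a(2-p)t^p,$$
where the term containing $n$ is absent if $n=\infty$. Therefore, for large $t$ and all $n$,
$$K_n(t)\ge\frac{2g_n-tg_n'-C}{g_n'}\ge c\,t^{p-1}.$$
Thus $\underline\kappa=+\infty$.

By (2.1), $tf_n(t)\ge4F_n(t)-C$. Hence
$$J_n(u)-\tfrac14J_n'(u)u\ge\tfrac14\|u\|^2-C. \tag{6.1}$$
Theorem 2(B) now gives:

> **(C)** Let $n_i\to\infty$, with $n_i=\infty$ allowed. If $u_i$ are critical points of $J_{n_i}$ with $J_{n_i}(u_i)\le C$, then a subsequence converges in $C^1(\overline\Omega)$ to a solution of (1.1).

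This proves the compactness assertion of Theorem 1.

We have $\nabla J_n=\mathrm{Id}-\mathcal A_n$, where $\mathcal A_nu=(-\Delta)^{-1}f_n(u)$. For finite $n$, $|f_n(t)|+|f_n'(t)|\le C_ne^{C_n|t|^p}$. By Moser–Trudinger, $\mathcal A_n$ is then compact and locally Lipschitz. With (6.1), this shows that $J_n$ satisfies the Palais–Smale condition for each finite $n$.

### Step 2. The linking sets

We construct closed symmetric sets $W$ and
$$\Sigma=\{u:\ \mathsf m(u)=4\varrho,\ \Pi(u)=0\}.$$
Here $\varrho>0$, the map $\Pi:H\to\mathbb R^l$ is odd and continuous, and $\mathsf m$ is even, continuous, positively homogeneous and positive off $0$. They will have three properties.

* **(W1)** $\Sigma\cap W=\emptyset$ and $\inf_\Sigma J>0$.
* **(W2)** $W$ is forward invariant under $\dot u=-\chi(u)\nabla J_n(u)$, for every finite $n$ and every locally Lipschitz $\chi:H\to[0,1]$.
* **(W3)** Every nonzero solution of (1.1) in $\overline{H\setminus W}$ changes sign.

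For every $\varepsilon>0$ we have $|f(t)|\le(\lambda+\varepsilon)|t|+C_\varepsilon t^2e^{2t^2}$. Also $F(t)\le\frac12tf(t)$. So for small $\|z\|$, Moser–Trudinger gives
$$\|f(z)\|_2\le(\lambda+\varepsilon)\|z\|_2+C_\varepsilon\|z\|^2,\qquad\int F(z)\le\tfrac12\|z\|_2\|f(z)\|_2 . \tag{6.2}$$

*Case $\lambda\ge\lambda_1(\Omega)$.* Take $W=\emptyset$ and $\mathsf m=\|\cdot\|$. Let $\Pi$ be the projection on the first $l$ eigenfunctions, where $\lambda_{l+1}(\Omega)>\lambda$. For small $\varrho$, (6.2) gives (W1). Testing (1.1) with the first eigenfunction gives (W3).

*Case $\lambda<\lambda_1(\Omega)$.* Let $\mathcal P$ be the cone of nonnegative functions in $H$. Put $\delta_\pm(u)=\operatorname{dist}(u,\pm\mathcal P)$ and $u_\pm=\max\{\pm u,0\}$. By (6.2), there are $\omega<1$ and $\varrho>0$ such that
$$\|f(z)\|_2\le\omega\sqrt{\lambda_1(\Omega)}\,\|z\|,\qquad\int F(z)\le\frac\omega2\|z\|^2\qquad\text{for }\|z\|\le2\varrho.$$
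Take
$$W=\{\min(\delta_+,\delta_-)\le\varrho\},\qquad\mathsf m=\delta_++\delta_-,\qquad\Pi=\delta_+-\delta_-,\qquad l=1.$$
Property (W3) is immediate.

Suppose $\delta_+(u)\le2\varrho$, and let $z$ be $u$ minus its nearest point in $\mathcal P$. Then $u_-\le|z|$ and $\|z\|=\delta_+(u)$. Since $\mathcal A_nu=\mathcal A_nu_+-\mathcal A_nu_-$ and $\mathcal A_nu_+\in\mathcal P$,
$$\delta_+(\mathcal A_nu)\le\|\mathcal A_nu_-\|\le\omega\,\delta_+(u),\qquad\int F(u_-)\le\frac\omega2\,\delta_+(u)^2. \tag{6.3}$$
The same holds with the signs exchanged.

The function $\delta_+$ is convex and Lipschitz. Along the flow, its upper right derivative is therefore at most $\chi(u)\big(\delta_+(\mathcal A_nu)-\delta_+(u)\big)$. This is nonpositive while $\delta_+\le2\varrho$. The same applies to $\delta_-$, which proves (W2).

On $\Sigma$ we have $\|u_\mp\|\ge\delta_\pm(u)=2\varrho$. So $\Sigma\cap W=\emptyset$, and (6.3) gives $J\ge4(1-\omega)\varrho^2$ on $\Sigma$. This proves (W1).

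### Step 3. Minimax values

Let $\gamma$ denote the genus. Let $\mathcal H$ be the set of odd continuous maps $H\to H$ that equal the identity on $\{J_1\le0\}$. It is closed under composition. For closed symmetric $A\subset H$, put
$$i(A)=\min_{\Phi\in\mathcal H}\gamma\big(A\cap\Phi^{-1}(\Sigma)\big).$$

If $H_m\subset H$ is a subspace of dimension $m$, then $i(H_m)\ge m-l$. Indeed, $J_1\le0$ outside a ball of $H_m$. So for $\Phi\in\mathcal H$, the set
$$O=\{u\in H_m:\mathsf m(\Phi(u))<4\varrho\}$$
is a bounded symmetric open neighbourhood of $0$ in $H_m$. By Borsuk–Ulam, $\gamma(\partial O)=m$. The zero set of the odd map $\Pi\circ\Phi:\partial O\to\mathbb R^l$ then has genus at least $m-l$, and it lies in $\Phi^{-1}(\Sigma)$.

For finite $n$ and $k\ge1$, define
$$X_n^c=\{J_n\le c\}\cup W,\qquad c_{k,n}=\inf\{c:\ i(X_n^c)\ge k\}.$$
By (W1) and the preceding paragraph,
$$0<\inf_\Sigma J\le c_{k,n}\le\max_{H_{k+l}}J_1<\infty .$$
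These numbers are nonincreasing in $n$ and nondecreasing in $k$. Put $c_k=\lim_nc_{k,n}>0$.

For $c>0$, let $\mathcal K_c$ be the set of solutions of (1.1) in $\overline{H\setminus W}$ with $J=c$. It is symmetric, does not contain $0$, and is compact in $C^1(\overline\Omega)$ by (C). Hence $\gamma(\mathcal K_c)<\infty$. By (W3), its elements change sign.

### Step 4. A deformation uniform in $n$

**Lemma 11.** *For each $c>0$ there is $\varepsilon>0$ such that, for all large finite $n$,*
$$i(X_n^{c+\varepsilon})\le i(X_n^{c-\varepsilon})+\gamma(\mathcal K_c).$$

*Proof.* Let $\mathcal U_\delta$ be the closed $\delta$-neighbourhood of $\mathcal K_c$ in $H$; it is empty if $\mathcal K_c$ is. Choose $\delta$ so small that $\gamma(\mathcal U_{2\delta})=\gamma(\mathcal K_c)$ and $\|f(u)\|_2$ is bounded on $\mathcal U_{2\delta}$. The second requirement can be met by Moser–Trudinger, because $\mathcal K_c$ is bounded in $L^\infty$.

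We claim that there are $\varepsilon_0\in(0,c/2)$ and $\beta_0>0$ such that, for large $n$, the set
$$Y_n=\{|J_n-c|\le\varepsilon_0\}\cap\overline{H\setminus W}$$
has these two properties:

1. All critical points of $J_n$ in $Y_n$ lie in $\mathcal U_{\delta/2}$.
2. $\|\nabla J_n\|\ge\beta_0$ on $Y_n\cap(\mathcal U_{2\delta}\setminus\mathcal U_{\delta/2})$.

Otherwise there are $n_i\to\infty$ and $u_i\in\overline{H\setminus W}\setminus\mathcal U_{\delta/2}$ with $J_{n_i}(u_i)\to c$, such that either the $u_i$ are critical, or $u_i\in\mathcal U_{2\delta}$ and $\nabla J_{n_i}(u_i)\to0$.

In the first case, (C) gives a limit in $\mathcal K_c$. In the second, $f_{n_i}(u_i)$ is bounded in $L^2$. Thus $\mathcal A_{n_i}u_i$, and hence $u_i$, has a strongly convergent subsequence. By Vitali's theorem, $f_{n_i}(u_i)$ and $F_{n_i}(u_i)$ converge in $L^1$, so the limit again lies in $\mathcal K_c$. Both cases contradict $u_i\notin\mathcal U_{\delta/2}$, and the claim follows.

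Put $\varepsilon=\min\{\varepsilon_0,\beta_0\delta/3\}$, and fix a large $n$. By property 1 and the Palais–Smale condition, $\|\nabla J_n\|\ge\beta_n>0$ on $Y_n\setminus\mathcal U_\delta$. Consider the globally defined odd flow
$$\dot u=-\chi_0(J_n(u))\,\frac{\nabla J_n(u)}{1+\|\nabla J_n(u)\|},$$
where $\chi_0:\mathbb R\to[0,1]$ is Lipschitz, vanishes on $(-\infty,0]$, and equals $1$ on $[c/2,\infty)$. Its time maps belong to $\mathcal H$, since $J_n\le J_1$. By (W2), it leaves $X_n^{c-\varepsilon}$ forward invariant.

Start in
$$A'=\{u\in X_n^{c+\varepsilon}:\operatorname{dist}(u,\mathcal K_c)\ge2\delta\}.$$
Until the trajectory enters $X_n^{c-\varepsilon}$, it stays in $Y_n$. During that time it cannot reach $\mathcal U_\delta$: by property 2, this would lower $J_n$ by at least $\beta_0\delta>2\varepsilon$. So $J_n$ decreases at rate at least $\beta_n^2/(1+\beta_n)$. Hence some time map $\eta$ sends $A'$ into $X_n^{c-\varepsilon}$.

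For any $\Phi\in\mathcal H$, subadditivity and monotonicity of the genus give
$$i(X_n^{c+\varepsilon})\le\gamma\big(A'\cap(\Phi\circ\eta)^{-1}(\Sigma)\big)+\gamma(\mathcal U_{2\delta})\le\gamma\big(X_n^{c-\varepsilon}\cap\Phi^{-1}(\Sigma)\big)+\gamma(\mathcal K_c).$$
Minimize over $\Phi$. ∎

### Step 5. Proof of Theorem 1

If $\mathcal K_{c_k}$ were empty, Lemma 11 would give $c_{k,n}\le c_k-\varepsilon$ for large $n$, which is impossible. So each $c_k$ is the energy of a sign-changing solution.

Suppose that $c_k\uparrow c<\infty$. Let $\varepsilon$ be given by Lemma 11 at the level $c$, and let $m=\gamma(\mathcal K_c)$. Choose $k$ with $c_k>c-\varepsilon$. For large $n$ we have $c_{k+m,n}<c+\varepsilon$, so $i(X_n^{c+\varepsilon})\ge k+m$. Lemma 11 gives $i(X_n^{c-\varepsilon})\ge k$. Then $c_k\le c_{k,n}\le c-\varepsilon$, a contradiction.

Hence $c_k\to\infty$. ∎
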